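\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ep}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\pa}{\partial}
\newcommand{\cR}{\mathcal R}
\newcommand{\norm}[1]{\Vert #1\Vert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Ran}{Ran}

\begin{document}
\title[Flow reversal and ancient solutions in the half-space]{Flow reversal, instability of oscillating Stokes layers, and bounded ancient Navier--Stokes flows in the half-space}
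\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a Liouville theorem of Jia, Seregin and \v Sver\'ak, every bounded ancient solution of the Stokes system in the half-space with the no-slip condition is a shear flow.
We show that the same statement is false for the Navier--Stokes equations in every dimension \(n\geq2\).
For \(n=2,3\) we construct an infinite-dimensional family of counterexamples which differ from a time-periodic shear flow by a field of finite energy.
They come from an instability theorem for Stokes' oscillating boundary layer.
At large Reynolds number \(R\), a periodic change of the driving waveform, smaller than any prescribed power of \(R^{-1}\), produces a positive Floquet exponent of order \(R\), and we determine this exponent to leading order.
The proof rests on the flow reversal in the layer, which makes the velocity profile unstable at every instant.
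The solutions are driven by a pressure gradient at infinity, so they are not mild.
\end{abstract}
\maketitle

\section{Introduction}

Bounded ancient solutions of the Navier--Stokes equations arise when a flow is magnified near a possible singular point, and their classification is a basic problem of the regularity theory.
In the plane they depend on time only \cite{KNSS}.
In the presence of a wall the natural candidates are the shear flows, and for the Stokes system there are no others \cite{JSS}.
Our aim is to show that for the nonlinear equations there are many others, already in two dimensions, and that they owe their existence to flow reversal near the wall.

The equations, posed in \(\R^n_+:=\R^{n-1}\times(0,\infty)\) with \(n\geq2\), are
\begin{equation}\label{NS}
\left\{
\begin{aligned}
&\pa_tu+u\cdot\nabla u-\Delta u+\nabla p=0,\quad\nabla\cdot u=0&&\text{in }\R^n_+\times(-\infty,0),\\
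&u=0&&\text{on }\pa\R^n_+\times(-\infty,0).
\end{aligned}
\right.
\end{equation}
We write \(x=(x',y)\) with \(y=x_n\).
By a \emph{waveform} we mean a smooth real periodic function \(g(t)\) with mean zero.
Let \(U_g(t,y)\) be the bounded time-periodic solution of \(\pa_tU=\pa_y^2U\), \(U(t,0)=g(t)\); it decays exponentially in \(y\) together with its derivatives.
For every \(R>0\), the shear flow
\begin{equation}\label{shear}
u^g:=R\,U_g(t,y)\,\mathbf e_1-R\,g(t)\,\mathbf e_1,\qquad p^g:=R\,g'(t)\,x_1
\end{equation}
solves \eqref{NS}.
The classical Stokes layer corresponds to
\begin{equation}\label{stokeslayer}
g_0(t)=\cos2t,\qquad U_{g_0}(t,y)=e^{-y}\cos(2t-y).
\end{equation}
In brief, we prove the following.
\begin{enumerate}
\item For every small wave number, the profile \eqref{stokeslayer} is unstable for the Euler equations at every instant.
\item For large \(R\), an extremely small periodic change of \(g_0\) turns these instantaneous instabilities into a Floquet instability of \eqref{shear}. To leading order, its exponent is the time average of the largest instantaneous growth rate.
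\item The unstable modes generate bounded ancient solutions of \eqref{NS} that are not shear flows.
\end{enumerate}

\medskip
\noindent{\bf Liouville theorems in the half-space.}
Koch, Nadirashvili, Seregin and \v Sver\'ak \cite{KNSS} proved the Liouville theorem in \(\R^2\) by means of the maximum principle for the vorticity.
A no-slip wall creates vorticity, and the argument does not extend to the half-plane.
Jia, Seregin and \v Sver\'ak \cite{JSS} classified the bounded ancient solutions of the linear problem in \(\R^n_+\) as shear flows.
The nonlinear problem was taken up by Seregin and \v Sver\'ak \cite{SS} and by Barker and Seregin \cite{BS}, who singled out the \emph{mild} solutions by a condition on the pressure which excludes nonzero shear flows.
In the half-plane, mild solutions are known to vanish if their energy is bounded \cite{Ser}, or if they have Type I decay and vorticity of one sign \cite{GHM}; see \cite{SZ} for recent work on steady flows.
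As far as we know, it has been open in every dimension whether the classification of \cite{JSS} holds for \eqref{NS}, and no bounded ancient solution other than a shear flow has been constructed.

\medskip
\noindent{\bf Stability of the Stokes layer.}
The early computations of von Kerczek and Davis \cite{KD} and of Hall \cite{Hall} found no growing Floquet mode of the Stokes layer.
Such modes were later found numerically, at higher Reynolds numbers, by Blennerhassett and Bassom \cite{BB}.
Cowley \cite{Cow} studied the inviscid instability of the instantaneous profiles, and Luo and Wu \cite{LW} compared instantaneous modes with Floquet modes.
Closest to our second result are the computations of Thomas, Blennerhassett, Bassom and Davies \cite{TBBD}, in which weak high-frequency noise in the waveform strongly destabilizes the layer.
On the rigorous side, Grenier's method \cite{Gre} derives growth over a short time from an unstable profile.
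It does not control a whole period, during which the dominant mode changes.
We know of no earlier proof that a flow of the form \eqref{shear} has a positive Floquet exponent.

\medskip
\noindent{\bf The mechanism.}
We start from an idea of Chang, Kang and Min \cite{CKM}.
They split a Stokes flow in the half-space into a potential part, which follows the time profile of the data instantly, a boundary correction, which remembers that profile through the kernel \(yt^{-3/2}e^{-y^2/(4t)}\), and a remainder.
The lag between the first two parts reverses the flow near the wall when the data are switched off.
Formula \eqref{shear} is this splitting without a remainder, and we use it on two time scales.

On the scale of the period, the lag creates a layer of reverse flow twice per period, and its crest then travels away from the wall.
The profile therefore always has an interior extremum, and every such extremum carries an unstable long wave.
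This does not yet give growth over many periods.
Each crest fades, and a disturbance survives only if it is passed on to the next one.

To pass it on, we add to \(g_0\) a weak pulse of duration \(R^{-1}\).
The boundary correction of the pulse has thickness \(R^{-1/2}\), which is also the thickness of the viscous sublayers of the unstable waves.
The resulting coupling between two waves can be computed, and it never vanishes; see \eqref{coefficient}.
Turning a solution toward the fastest growing direction by a small perturbation goes back to Millionshchikov \cite{Mil}, who could perturb the coefficient matrix of an ordinary differential equation freely.
Here only one scalar function of time is available.

\subsection{Main results}
We use the following notion of solution (compare \cite{JSS,SS}).

\begin{definition}
A field \(u\in L^\infty(\R^n_+\times(-\infty,0))\) is a {\bf bounded ancient solution} of \eqref{NS} if
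\[
\iint u\cdot(\pa_t\zeta+\Delta\zeta)+u\otimes u:\nabla\zeta=0,\qquad\iint u\cdot\nabla q=0
\]
for all smooth \(\zeta\), \(q\) with compact support in \(\overline{\R^n_+}\times(-\infty,0)\) such that \(\nabla\cdot\zeta=0\) and \(\zeta|_{y=0}=0\).
It is a {\bf shear flow} if it is independent of \(x'\) and \(u_n=0\).
\end{definition}

The first theorem answers the classification question in the negative.

\begin{theorem}[\bf Ancient solutions that are not shear flows]\label{thmancient}
Let \(n\in\{2,3\}\) and \(K\in\mathbb N\).
For every sufficiently large \(R\) there are a waveform \(g\) with \(\norm{g-g_0}_{C^K(\R)}\leq R^{-K}\), a number \(\sigma_0>0\), and bounded ancient solutions \(u=u^g+v\) of \eqref{NS} such that
\begin{gather*}
v\in C((-\infty,0];H^2(\R^n_+))\cap C^1((-\infty,0];L^2(\R^n_+)),\\
v(0)\neq0,\qquad\norm{v(t)}_{L^2}+\norm{v(t)}_{L^\infty}\leq e^{\sigma_0t}\quad(t\leq0).
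\end{gather*}
They are parametrized injectively by a punctured ball in an infinite-dimensional Hilbert space, and none of them is a shear flow.
\end{theorem}

Adding variables on which the solution does not depend gives counterexamples for all \(n\geq2\).

To state the instability behind this theorem, we replace \(x_1\) by \(x_1+R\int_0^tg\).
In the new coordinates, \(v=u-u^g\) satisfies
\begin{equation}\label{pert}
\pa_tv-\Delta v+R\,(U_g\,\pa_1v+v_n\,\pa_yU_g\,\mathbf e_1)+\nabla q=-v\cdot\nabla v,\qquad\nabla\cdot v=0,\qquad v|_{y=0}=0.
\end{equation}
Let \(n=2\), \(\al>0\), and let \(T\) be a period of \(g\).
The linear part of \eqref{pert} acts on fields \(e^{i\al x_1}f(y)\) with \(f\in L^2\).
We write the spectral radius of its solution operator over \([0,T]\) as \(e^{\sigma T}\), and call \(\sigma=\sigma(R,g,\al)\) the {\bf Floquet exponent}.
We compare it with the Rayleigh problem for the frozen profile \(U=U_{g_0}(t,\cdot)\),
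\begin{equation}\label{rayleigh}
(U-c)(\psi''-\al^2\psi)=U''\psi,\qquad0\neq\psi\in H^1_0(0,\infty).
\end{equation}
Let \(\gamma_\al(t)\) be the largest value of \(\al\Im c\) among its eigenvalues with \(\Im c>0\), or zero if there is none, and let \(\bar\gamma_\al:=\frac1\pi\int_0^\pi\gamma_\al(t)\,dt\).

\begin{theorem}[\bf Floquet instability]\label{thmfloquet}
There exists \(\al_0>0\) such that the following holds for \(0<\al<\al_0\).
\begin{itemize}
\item[(i)] \(\bar\gamma_\al>0\). Moreover, with \(k_0:=\frac{\sqrt3}2(\frac\pi2)^{2/3}\),
\[
\lim_{\al\to0}\al^{-5/3}\,\bar\gamma_\al=\frac{k_0(1-e^{-\pi})}{\sqrt2\,\pi}.
\]
\item[(ii)] Let \(\delta>0\) and \(K\in\mathbb N\).
For every \(R\geq R_0(\al,\delta,K)\) there is a waveform \(g\), whose period is a multiple of \(\pi\), such that
\[
\norm{g-g_0}_{C^K(\R)}\leq R^{-K},\qquad\bigl|R^{-1}\sigma(R,g,\al)-\bar\gamma_\al\bigr|\leq\delta.
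\]
\end{itemize}
\end{theorem}

\begin{remark}
\begin{itemize}
\item[(i)] In Theorem \ref{thmancient}, \(\nabla p-Rg'\mathbf e_1\) is square integrable, so the solutions are not mild.
The conjecture of \cite{SS} that \emph{mild} bounded ancient solutions in the half-space vanish is not decided here.
However, once \(u\) is rescaled to have supremum one, the pressure gradient at infinity is \(O(R^{-2})\).
Thus no smallness assumption on this gradient restores the classification.
\item[(ii)] We do not prove instability for \(g_0\) itself, and the period of \(g\) may be very long.
\end{itemize}
\end{remark}

Section \ref{prelim} sets up the linearized problem and states three auxiliary lemmas.
The frozen profiles are analyzed in Section \ref{frozen}.
In Section \ref{growth} we compute the effect of a pulse, obtain growth over one period in Proposition \ref{propperiod}, and prove Theorems \ref{thmfloquet} and \ref{thmancient}.
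The auxiliary lemmas are proved in the Appendix.

\section{Preliminaries}\label{prelim}

We put \(\ep:=R^{-1}\) and use the fast time \(\tau=t/\ep\).
Except in Section \ref{frozen}, the wave number \(\al>0\) is fixed, and constants may depend on it.
Up to the end of Section \ref{secperiod}, constants do not depend on \(\ep\).
Fractional powers of complex numbers are principal values.

Let
\[
H:=\{f\in L^2((0,\infty);\C^2):\ i\al f_1+f_2'=0,\ f_2(0)=0\},
\]
with norm \(\norm\cdot\) and orthogonal projection \(P:L^2\to H\).
The kernel of \(P\) consists of the fields \((i\al q,q')\) with \(q\in H^1\), and \(H_c:=H\cap C_c^\infty(0,\infty)\) is dense in \(H\).
The Stokes operator \(Af=P(-f''+\al^2f)\), with domain \(H\cap H^2\cap H^1_0\), is self-adjoint, and \(A\geq\al^2\).
For a complex function \(U(y)\) we set
\[
B(U)f:=P(i\al Uf+U'f_2\mathbf e_1),\qquad\norm U_*:=\norm U_{L^\infty}+\norm{yU'}_{L^\infty}.
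\]
Hardy's inequality gives \(\norm{f_2/y}\leq2\al\norm{f_1}\), and hence
\begin{equation}\label{hardy}
\norm{B(U)}\leq2\al\norm U_*.
\end{equation}
Note that \(\norm\cdot_*\) is invariant under dilations in \(y\).
The linear part of \eqref{pert} becomes
\begin{equation}\label{linear}
\pa_\tau f=-\ep Af-B(U_g(\ep\tau))f.
\end{equation}

\subsection{Spectral estimates}
For \(\ep\geq0\) let
\[
L_\ep(t):=-\ep A-B(U_{g_0}(t)),\qquad\cR_\ep(\la,t):=(\la-L_\ep(t))^{-1}.
\]
By \eqref{hardy}, \(\norm{L_\ep(t)-L_\ep(s)}\leq C|t-s|\).
The map \(f\mapsto P(U'f_2\mathbf e_1)\) is compact when \(U'\) is bounded and tends to zero at infinity, because \(\norm{f_2}_{H^1}\leq C\norm f\).
The rest of \(L_\ep(t)\) generates a contraction semigroup.
So the spectrum of \(L_\ep(t)\) in \(\{\Re\la>0\}\) is a bounded set of isolated eigenvalues of finite multiplicity.
For \(\ep=0\), writing \(f=(\psi',-i\al\psi)\), we see that they are the numbers \(\la=-i\al c\) with \(c\) as in \eqref{rayleigh}.

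\begin{definition}
A number \(\beta>0\) is a {\bf level} on a compact interval \(J\), possibly a point, if no \(L_0(t)\) with \(t\in J\) has an eigenvalue on the line \(\Re\la=\beta\).
We then denote by \(\Pi^\beta_\ep(t)\) the Riesz projection of \(L_\ep(t)\) for \(\{\Re\la>\beta\}\).
\end{definition}

The first two lemmas are of a familiar type; compare \cite{SF,ABC} and \cite{Cop}, respectively.

\begin{lemma}\label{lemspec}
\begin{itemize}
\item[(i)] On compact sets of pairs \((\la,t)\) with \(\Re\la>0\) and \(\la\) outside the spectrum of \(L_0(t)\), the resolvents \(\cR_\ep\) exist for small \(\ep\) and are uniformly bounded. As \(\ep\to0\), \(\cR_\ep\to\cR_0\) and \(\cR_\ep^*\to\cR_0^*\) strongly.
\item[(ii)] Let \(\beta\) be a level on \(J\).
Then \(\Pi=\Pi^\beta_\ep(t)\) is defined for small \(\ep\) and converges to \(\Pi^\beta_0(t)\) in norm, uniformly on \(J\).
There is \(\kappa>0\) such that, for \(t\in J\), \(s\geq0\) and small \(\ep\),
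\begin{equation}\label{dichotomy}
\norm{e^{sL_\ep(t)}(I-\Pi)}\leq Ce^{(\beta-2\kappa)s},\qquad\norm{e^{-sL_\ep(t)}\Pi}\leq Ce^{-(\beta+2\kappa)s}.
\end{equation}
\end{itemize}
\end{lemma}

\begin{lemma}\label{lemslow}
Let \(\beta\) be a level on \(J=[t_0,t_1]\), with \(\kappa\) as in \eqref{dichotomy}.
Put \(\tau_1:=(t_1-t_0)/\ep\), \(\Pi(\tau):=\Pi^\beta_\ep(t_0+\ep\tau)\) and \(N_b(f):=\sup_{0\leq\tau\leq\tau_1}e^{-b\tau}\norm{f(\tau)}\).
Let \(f\) be a mild solution of
\begin{equation}\label{slow}
\pa_\tau f=\bigl(L_\ep(t_0+\ep\tau)+E(\tau)\bigr)f+h,\qquad0\leq\tau\leq\tau_1,
\end{equation}
where \(E\) and \(h\) are continuous and \(\norm{E(\tau)}\leq\ep\).
Then, for small \(\ep\) and \(b\in\{\beta,\beta+\kappa\}\),
\begin{align}
e^{-b\tau}\norm{(I-\Pi(\tau))f(\tau)}&\leq C\bigl(e^{-\kappa\tau}\norm{f(0)}+\ep N_b(f)+N_b(h)\bigr),\label{slow1}\\
e^{-b\tau}\norm{\Pi(\tau)f(\tau)}&\leq C\bigl(e^{-\kappa(\tau_1-\tau)}e^{-b\tau_1}\norm{f(\tau_1)}+\ep N_b(f)+N_b(h)\bigr),\label{slow2}\\
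N_b(f)&\leq C\bigl(\norm{f(0)}+e^{-b\tau_1}\norm{\Pi(\tau_1)f(\tau_1)}+N_b(h)\bigr).\label{slow3}
\end{align}
\end{lemma}

The third lemma describes the resolvent in the viscous sublayer.
We fix \(t\), omit it from the notation, and write \(U=U_{g_0}(t,\cdot)\).

\begin{lemma}\label{lemlayer}
Let \(\varphi,\varphi^*\in H_c\), and let \(\la,\mu\) range over a compact subset of \(\{\Re\la>0\}\) that does not meet the spectrum of \(L_0\).
The first components of \(f^\ep:=\cR_\ep(\la)\varphi\) and \(w^\ep:=\cR_\ep(\mu)^*\varphi^*\) are bounded in \(L^\infty\), uniformly for small \(\ep\), and \(f^0_1,w^0_1\) are bounded in \(H^1\).
For every \(Z\geq0\), as \(\ep\to0\),
\[
f_1^\ep(\sqrt\ep Z)\to f^0_1(0)\,(1-e^{-lZ}),\qquad\overline{w_1^\ep(\sqrt\ep Z)}\to\overline{w_1^0(0)}\,(1-e^{-mZ}),
\]
where \(l:=(\la+i\al U(0))^{1/2}\) and \(m:=(\mu+i\al U(0))^{1/2}\).
\end{lemma}

These lemmas are proved in Appendices \ref{appspec}--\ref{applayer}.

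\subsection{The boundary correction of a pulse}
A \emph{pulse} is a real function \(k\in C_c^\infty(0,1)\) with \(\int k=0\).
The solution of \(\pa_\tau V=\ep\pa_y^2V\) with \(V(\tau,0)=k(\tau)\) that vanishes for \(\tau\leq0\) is
\[
V_k(\tau,y)=\int_0^\tau\mathcal P\Bigl(\tau-s,\frac y{\sqrt\ep}\Bigr)k(s)\,ds,\qquad\mathcal P(\tau,Z):=\frac Z{\sqrt{4\pi}\,\tau^{3/2}}e^{-\frac{Z^2}{4\tau}}.
\]
We have \(\mathcal P=\pa_\tau\operatorname{erfc}(Z/(2\sqrt\tau))\), and the \(\norm\cdot_*\)-norm of this complementary error function is independent of \(\tau\).
An integration by parts shows that \(V_k\) is bounded and continuous in \(\tau\) for the norm \(\norm\cdot_*\).
Since \(\norm{\pa_\tau\mathcal P(\tau)}_*=C\tau^{-2}\) and \(\int k=0\), we obtain
\begin{equation}\label{tail}
\norm{V_k(\tau)}_*\leq C_k(1+\tau)^{-2}\qquad(\tau\geq0).
\end{equation}
With \(\hat k(s):=\int e^{-s\tau}k(\tau)\,d\tau\), we also have
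\begin{equation}\label{laplace}
\int_0^\infty e^{-s\tau}V_k(\tau,y)\,d\tau=\hat k(s)\,e^{-\sqrt s\,y/\sqrt\ep}\qquad(\Re s>0).
\end{equation}

\section{Instability of the instantaneous profiles}\label{frozen}

In this section \(U=U_{g_0}(t,\cdot)\).
The critical points of \(U\) are the points \(y\geq0\) with \(y\equiv2t-\frac\pi4\pmod\pi\).
At each of them,
\begin{equation}\label{critical}
U=\pm e^{-y}/\sqrt2,\qquad U''=-2U.
\end{equation}
In particular, the critical values are nonzero and have distinct moduli.
We show that each interior critical point produces an unstable eigenvalue.
Long-wave modes attached to an extremum of the velocity appear in the formal analysis of Drazin and Howard \cite{DH}.

\begin{proposition}\label{propfrozen}
There is \(\al_0>0\) such that, for \(0<\al<\al_0\),
\begin{itemize}
\item[(i)] \(\gamma_\al(t)>0\) for every \(t\);
\item[(ii)] \(L_0(0)\) has exactly one eigenvalue with real part \(\gamma_\al(0)\), and it is algebraically simple.
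\end{itemize}
Moreover, the limit in Theorem \ref{thmfloquet}(i) holds.
\end{proposition}

\begin{proof}
By \eqref{hardy}, all eigenvalues satisfy \(|c|\leq4\).
We fix \(\theta>0\) and work in the region
\begin{equation}\label{region}
|c|\leq4,\qquad\Im c\geq\theta\al^{2/3}.
\end{equation}

{\it\underline{1. The dispersion function}.}\quad
Put \(W:=U-c\) and \(a:=c^2/W^2\).
With \(\psi=WX_1\), the differential equation in \eqref{rayleigh} reads \((W^2X_1')'=\al^2W^2X_1\), that is,
\[
X_1'=-\al aX_2,\qquad X_2'=-\al a^{-1}X_1.
\]
Its decaying solution is \(X=e^{-\al y}\tilde X\), where
\[
\tilde X(y)=\binom11+\al\int_y^\infty\exp\left[\al(s-y)\begin{pmatrix}-1&1\\1&-1\end{pmatrix}\right]\begin{pmatrix}0&a-1\\a^{-1}-1&0\end{pmatrix}\tilde X(s)\,ds.
\]
The matrix exponential has norm one and \(a^{\pm1}-1\) decays exponentially, so this Volterra equation has a unique bounded solution, holomorphic in \(c\) for \(\Im c>0\).
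The eigenvalues are the zeros of \(D(c):=X_1(0)\).

A simple zero gives an algebraically simple eigenvalue.
Indeed, the eigenspace is spanned by \(\psi=WX_1\).
A generalized eigenfunction \(\psi_1\in H^1_0\) would satisfy, after normalization, \(W(\psi_1''-\al^2\psi_1)-U''\psi_1=\psi''-\al^2\psi\).
The decaying function \(\pa_c\psi\) solves the same equation.
Hence \(\psi_1-\pa_c\psi\) would be a multiple of \(\psi\), which forces \(D'(c)=0\).

We next claim that, for integers \(y_0\) with \(0\leq y_0\leq Y:=3\ln\frac1\al\),
\begin{equation}\label{aint}
\al\int_{y_0}^Y|a|\,dy\leq4\al Y+C\theta^{-3/2}e^{-3y_0/2},
\end{equation}
with an absolute constant \(C\).
On an interval \([j,j+1]\) with \(|c|\geq2e^{-j}\) we have \(|a|\leq4\).
On any interval \([j,j+1]\), the function \(e^jU\) is bounded in \(C^3\), and its first two derivatives are not simultaneously small.
Thus \(\{|e^jU-\Re(e^jc)|\leq s\}\) has measure at most \(C\sqrt s\) there, and
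\[
\int_j^{j+1}|W|^{-2}dy\leq Ce^{2j}(e^j\Im c)^{-3/2}.
\]
Using this when \(|c|<2e^{-j}\) and summing gives \eqref{aint}.

For \(y\geq Y\) and small \(\al\), we have \(|a^{\pm1}-1|\leq\al^2e^{Y-y}\).
Hence \(X(Y)=(1,1)+o(1)\) as \(\al\to0\).
For \(y\leq Y\),
\[
X_1(y)=X_1(Y)+\al X_2(Y)\int_y^Ya\,ds+\al^2\int_y^Y\!\!\int_s^Y\frac{W(s')^2}{W(s)^2}X_1(s')\,ds'\,ds.
\]
The last operator has norm at most \(25\al^2Y^2(\Im c)^{-2}=o(1)\) on \(L^\infty(0,Y)\).
Together with \eqref{aint}, this gives
\begin{equation}\label{Dasym}
D(c)=1+\al\int_0^Y\frac{c^2}{(U-c)^2}\,dy+o(1),
\end{equation}
uniformly in \(t\) and in the region \eqref{region}.

{\it\underline{2. The limit \(\al\to0\)}.}\quad
Consider a sequence along which \(\al\to0\), \(t\to t_*\) and \(c\to c_*\), with \(c\) in \eqref{region}.
By \eqref{aint}, the range \(y\geq y_0\) contributes arbitrarily little to \eqref{Dasym} if \(y_0\) is large.
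A bounded interval on which \(|W|\) or \(|U'|\) is bounded below contributes \(O(\al/\Im c)=o(1)\).
Therefore
\begin{equation}\label{Dregular}
D(c)\to1\quad\text{if \(c_*\) is not a critical value of \(U_{g_0}(t_*,\cdot)\) on }[0,\infty).
\end{equation}

Suppose now that \(c_*\) is the value at a critical point \(y_*>0\).
Let \(u_*=u_*(t)\) be the nearby critical value of \(U\), and write \(c=u_*+\al^{2/3}\zeta\).
Only a neighborhood of \(y_*\), of arbitrarily small radius \(\rho\), contributes in the limit.
By \eqref{critical}, it has a coordinate \(s\) with \(U=u_*(1-s^2)\) and \(dy=(1+O(\rho))\,ds\).
With \(s=\al^{1/3}\eta\), its contribution is
\[
\frac{c^2}{u_*^2}\int\frac{1+O(\rho)}{(\eta^2+\zeta/u_*)^2}\,d\eta,
\]
taken over an interval that exhausts \(\R\).
The integral \(\int_\R|\eta^2+\zeta/u_*|^{-2}d\eta\) is bounded for \(\Im\zeta\geq\theta\) and tends to zero as \(|\zeta|\to\infty\).
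Letting \(\al\to0\) and then \(\rho\to0\), we obtain
\begin{equation}\label{Dcritical}
D(c)-\Bigl(1+\frac\pi2\Bigl(\frac\zeta{u_*}\Bigr)^{-3/2}\Bigr)\to0.
\end{equation}
The function in parentheses has exactly one zero in \(\{\Im\zeta>0\}\), namely one of \(u_*(\frac\pi2)^{2/3}e^{\pm2\pi i/3}\).
This zero is simple, and its imaginary part is \(k_0|u_*|\).

{\it\underline{3. Conclusion}.}\quad
If (i) failed along a sequence \(\al\to0\), \(t\to t_*\), we could choose a critical point \(y_*>0\) and \(\theta<k_0|u_*(t_*)|\).
Then \eqref{Dcritical} and Hurwitz's theorem would produce a zero of \(D\), a contradiction.

Next, fix \(t\) such that \(y=0\) is not critical, for instance \(t=0\).
Let \(y_*(t)\in(0,\pi)\) be the first critical point, with value \(u_*\), and take \(\theta=\frac12k_0|u_*|\).
The other critical values have modulus at most \(e^{-\pi}|u_*|\).
By \eqref{Dregular}, \eqref{Dcritical} and Hurwitz's theorem, for small \(\al\) the function \(D\) has exactly one zero in \eqref{region}, and it is simple.
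This proves (ii), and it shows that \(\al^{-5/3}\gamma_\al(t)\to k_0e^{-y_*(t)}/\sqrt2\).
For a large absolute constant \(\theta\), \eqref{aint} and \eqref{Dasym} exclude zeros in \eqref{region} for all \(t\), so \(\al^{-5/3}\gamma_\al\) is bounded.
Dominated convergence gives the limit of \(\al^{-5/3}\bar\gamma_\al\).
\end{proof}

\section{Growth over many periods and construction of ancient solutions}\label{growth}

We fix \(\al\in(0,\al_0)\) and write \(\gamma=\gamma_\al\).
This function is positive and \(\pi\)-periodic.
It is continuous, because isolated eigenvalues of finite multiplicity depend continuously on the operator.
We also fix \(K\in\mathbb N\), and all pulses will have the amplitude
\[
z:=\ep^{2K+2}.
\]

\subsection{Transfer between unstable modes}
The next lemma is the central computation.
It shows that a pulse couples any combination of slower unstable modes to a faster one.

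\begin{lemma}[\bf Coupling by a pulse]\label{lemcoupling}
Let \(0<\beta'<\beta<\gamma(t_0)\) be levels at \(t_0\), and write \(L_\ep=L_\ep(t_0)\), \(\Pi_\ep=\Pi_\ep^\beta(t_0)\) and \(\Pi_\ep'=\Pi_\ep^{\beta'}(t_0)-\Pi_\ep\).
There are \(\varphi^*\in H_c\), a finite set \(\mathcal K\) of pulses and \(c_1>0\) such that the integrals
\[
I_\ep(k,f):=\int_0^\infty\bigl\langle B(V_k(\tau))\,e^{\tau L_\ep}f,\ (e^{-\tau L_\ep}\Pi_\ep)^*\varphi^*\bigr\rangle\,d\tau
\]
satisfy \(\max_{k\in\mathcal K}|I_\ep(k,f)|\geq c_1\sqrt\ep\,\norm f\) for all small \(\ep\) and all \(f\in\Ran\Pi_\ep'\).
\end{lemma}

\begin{proof}
{\it\underline{1. Eigenvectors slip along the wall}.}\quad
Consider eigenvectors \(f\) of \(L_0\) and \(w\) of \(L_0^*\) whose eigenvalues have positive real part.
Then \(f_2\) solves \eqref{rayleigh}, and \(w_2\) solves
\[
(U-\bar c)(w_2''-\al^2w_2)+2U'w_2'=0
\]
for some nonreal \(c\).
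Both are regular equations of second order, and \(f_2(0)=w_2(0)=0\).
Hence \(f_2'(0)\) and \(w_2'(0)\) are nonzero, that is,
\begin{equation}\label{slip}
f_1(0)\neq0,\qquad w_1(0)\neq0.
\end{equation}

Choose an eigenvector \(w\) with \(L_0^*w=\bar\mu_0w\) and \(\Re\mu_0>\beta\).
Since \(H_c\) is dense and the projections have finite rank, there is \(\varphi^*\in H_c\) with \(\Pi_0^*\varphi^*=w\), and there is a subspace \(\mathcal X\subset H_c\) which \(\Pi_0'\) maps isomorphically onto \(\Ran\Pi_0'\).
By Lemma \ref{lemspec}(ii), every \(f\in\Ran\Pi_\ep'\) equals \(\Pi_\ep'\varphi\) for some \(\varphi\in\mathcal X\), and \(\norm f\leq C\norm\varphi\).

{\it\underline{2. The limit of \(\ep^{-1/2}I_\ep\)}.}\quad
Let \(\Lambda'\) and \(\Lambda\) be contours in \(\{\beta'<\Re\la<\beta\}\) and \(\{\Re\mu>\beta\}\), respectively, which enclose the eigenvalues of \(L_0\) in these regions.
We write the two exponentials as Cauchy integrals and apply \eqref{laplace}.
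With \(r:=(\mu-\la)^{1/2}\) and \(f^\ep,w^\ep\) as in Lemma \ref{lemlayer},
\[
I_\ep(k,\Pi_\ep'\varphi)=\frac1{(2\pi i)^2}\oint_\Lambda\oint_{\Lambda'}\hat k(\mu-\la)\,\bigl\langle B(e^{-ry/\sqrt\ep})f^\ep,w^\ep\bigr\rangle\,d\la\,d\mu.
\]
Since \(f_2^\ep=-i\al\int_0^yf_1^\ep\) and \(|f_2^\ep w_2^\ep|\leq Cy^2\), the inner product equals
\[
i\al\sqrt\ep\int_0^\infty e^{-rZ}\Bigl(f_1^\ep(\sqrt\ep Z)+r\int_0^Zf_1^\ep(\sqrt\ep Z')\,dZ'\Bigr)\overline{w_1^\ep(\sqrt\ep Z)}\,dZ+O(\ep^{3/2}).
\]
By Lemma \ref{lemlayer}, the integral converges boundedly to \(s_\varphi(\la)\,s^*(\mu)\,\mathcal C(\la,\mu)\), where
\begin{gather*}
s_\varphi(\la):=(\cR_0(\la)\varphi)_1(0),\qquad s^*(\mu):=\overline{(\cR_0(\mu)^*\varphi^*)_1(0)},\\
\mathcal C(\la,\mu):=\int_0^\infty e^{-rZ}\Bigl(1-e^{-lZ}+r\int_0^Z(1-e^{-lZ'})\,dZ'\Bigr)(1-e^{-mZ})\,dZ.
\end{gather*}
The Laplace transform of the middle factor at the point \(s\) is \(l(s+r)s^{-2}(s+l)^{-1}\).
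Evaluating it at \(s=r\) and at \(s=r+m\), we find
\begin{equation}\label{coefficient}
\mathcal C(\la,\mu)=\frac{2l}{r(r+l)}\left[1-\frac r{r+m}\cdot\frac{2r+m}{2r+2m}\cdot\frac{r+l}{r+l+m}\right].
\end{equation}
The numbers \(r,l,m\) lie in the sector \(|\arg s|<\frac\pi4\), in which \(|s+s'|>|s|\).
So each of the three fractions in the bracket has modulus less than one, and \(\mathcal C\) is holomorphic and \emph{nowhere zero} for \(0<\Re\la<\Re\mu\).

By the \(H^1\) bounds in Lemma \ref{lemlayer}, \(s_\varphi\) and \(s^*\) are meromorphic, and their Laurent coefficients are obtained by taking traces in the Laurent expansions of the resolvents.
In particular, \(s^*(\mu)-\overline{w_1(0)}/(\mu-\mu_0)\) is holomorphic inside \(\Lambda\).
Therefore
\begin{equation}\label{Ilimit}
\ep^{-1/2}I_\ep(k,\Pi'_\ep\varphi)\to i\al\,\overline{w_1(0)}\int_0^1k(\tau)\,\varrho_\varphi(\tau)\,d\tau,
\end{equation}
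where
\[
\varrho_\varphi(\tau):=\frac1{2\pi i}\oint_{\Lambda'}e^{-(\mu_0-\la)\tau}s_\varphi(\la)\,\mathcal C(\la,\mu_0)\,d\la.
\]

{\it\underline{3. Choice of the pulses}.}\quad
Let \(0\neq\varphi\in\mathcal X\).
Then \(\cR_0(\la)\varphi\) has a pole inside \(\Lambda'\), and its leading coefficient is an eigenvector.
By \eqref{slip} and \eqref{coefficient}, \(s_\varphi\,\mathcal C(\cdot,\mu_0)\) has a pole there too.
Thus \(\varrho_\varphi\) is a nonzero exponential polynomial which tends to zero as \(\tau\to\infty\).
It is not constant on \((0,1)\), so the limit \eqref{Ilimit} is nonzero for some pulse \(k\).
The limits are linear functionals of \(\varphi\) and \(\dim\mathcal X<\infty\).
Hence finitely many of them have no common zero other than \(\varphi=0\), and the convergence in \eqref{Ilimit} is uniform on the unit sphere of \(\mathcal X\).
The lemma follows.
\end{proof}

\begin{lemma}[\bf Growth on one interval]\label{lemgrowth}
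Let \(\beta<\gamma(t_0)\) be a level on \(J=[t_0,t_1]\), let \(\beta'\) be a level at \(t_0\), and put \(\tau_1=(t_1-t_0)/\ep\).
There is a finite set \(\mathcal K\ni0\) of pulses with the following property for small \(\ep\).
Suppose that \(E\) is continuous, \(\norm{E(\tau)}\leq\ep/2\), and
\[
\norm{(I-\Pi_\ep^{\beta'}(t_0))f}\leq\ep^{3/4}\norm f.
\]
Then, for some \(k\in\mathcal K\), the solution of
\[
\pa_\tau f^k=\bigl(L_\ep(t_0+\ep\tau)+E(\tau)-zB(V_k(\tau))\bigr)f^k,\qquad f^k(0)=f,
\]
satisfies
\begin{equation}\label{growthconc}
\norm{f^k(\tau_1)}\geq e^{\beta\tau_1}\norm f,\qquad\norm{(I-\Pi_\ep^\beta(t_1))f^k(\tau_1)}\leq\ep^{3/4}\norm{f^k(\tau_1)}.
\end{equation}
\end{lemma}

\begin{proof}
Let \(\mathcal K\) consist of \(0\) and, if \(\beta'<\beta\), of the pulses of Lemma \ref{lemcoupling}.
We may assume \(\norm f=1\).
By \eqref{hardy} and \eqref{tail}, \(\norm{B(V_k)}\leq C\), so Lemma \ref{lemslow} applies to each \(f^k\).
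If the first inequality in \eqref{growthconc} holds, then \eqref{slow3} gives \(N_\beta(f^k)\leq Ce^{-\beta\tau_1}\norm{f^k(\tau_1)}\), and the second follows from \eqref{slow1}.

Suppose, then, that the first inequality fails for every \(k\in\mathcal K\).
We abbreviate \(L=L_\ep(t_0)\) and \(\Pi=\Pi^\beta_\ep(t_0)\).
By \eqref{slow3}, \(N_\beta(f^k)\leq C\), and then \(\norm{\Pi f}\leq C\ep\) by \eqref{slow2}.
Hence \(f^\flat:=(I-\Pi)\Pi^{\beta'}_\ep(t_0)f\) satisfies \(\norm{f-f^\flat}\leq C\ep^{3/4}\).
In particular \(\norm{f^\flat}\geq\frac12\), which forces \(\beta'<\beta\), and \(f^\flat\in\Ran\Pi'_\ep\).

The function \(F(\tau):=e^{\tau L}f^\flat\) is bounded by \(Ce^{\beta\tau}\).
So \(f^k-F\) solves an equation of the form \eqref{slow} with \(\norm{h(\tau)}\leq C\ep(1+\tau)e^{\beta\tau}\).
Likewise, \(d:=f^k-f^0\) solves \eqref{slow} with \(d(0)=0\) and \(h=-zB(V_k)f^k\).
Both differences are \(O(e^{\beta\tau_1})\) at \(\tau_1\), and \(e^{-\kappa\tau_1}\leq z\) for small \(\ep\).
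Therefore \eqref{slow3} gives
\begin{equation}\label{differences}
N_{\beta+\kappa}(f^k-F)\leq C\ep^{3/4},\qquad N_{\beta+\kappa}(d)\leq Cz.
\end{equation}

Let \(w(\tau):=(e^{-\tau L}\Pi)^*\varphi^*\), so that \(\pa_\tau w=-L^*w\) and \(\norm{w(\tau)}\leq Ce^{-(\beta+2\kappa)\tau}\).
Then
\[
\frac d{d\tau}\ip dw=\bigl\langle(L_\ep(t_0+\ep\tau)-L+E)d,\,w\bigr\rangle-z\,\ip{B(V_k)f^k}w.
\]
We integrate over \([0,\tau_1]\).
By \eqref{differences}, the boundary term and the first integral on the right are \(O(\ep z)\).
Thus \(\int_0^{\tau_1}\ip{B(V_k)f^k}w\,d\tau=O(\ep)\).
Replacing \(f^k\) by \(F\) and \(\tau_1\) by \(\infty\), we obtain \(|I_\ep(k,f^\flat)|\leq C\ep^{3/4}\) for all \(k\in\mathcal K\).
For small \(\ep\) this contradicts Lemma \ref{lemcoupling}.
\end{proof}

\subsection{Growth over a period}\label{secperiod}
By Proposition \ref{propfrozen}(ii), there are \(t_*\in(0,\pi)\) and a level \(\beta_*<\gamma(0)\) on \([0,t_*]\) whose projections have rank one.
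We put
\[
\Pi_*:=\Pi^{\beta_*}_\ep(0),\qquad\Gamma:=\int_0^\pi\gamma\,dt,\qquad\delta_*:=\int_0^{t_*}(\gamma-\beta_*)\,dt>0,
\]
and introduce the cones
\[
\mathfrak C_s:=\{f\in H:\ \norm{(I-\Pi_*)f}\leq s\norm{\Pi_*f}\}.
\]
Let \(0<\delta<\min\{\frac14\delta_*,\ \gamma(0)-\beta_*\}\).
All but a discrete set of positive numbers are levels at a given time, and a level at one time is a level at nearby times.
By compactness, there is a partition \(0=t_0<\dots<t_N=\pi\) containing \(t_*\), with levels \(\beta_j,\beta_j^+\) on \([t_j,t_{j+1}]\) such that
\begin{equation}\label{levels}
\gamma-\frac\delta\pi\leq\beta_j<\gamma<\beta_j^+\leq\gamma+\frac\delta\pi\qquad\text{on }[t_j,t_{j+1}].
\end{equation}
The projections for \(\beta_j^+\) vanish.
So \eqref{slow3}, applied on successive intervals, shows that for small \(\ep\) every solution of \(\pa_\tau f=(L_\ep(\ep\tau)+E)f\) with \(\norm E\leq\ep\) satisfies
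\begin{equation}\label{upper}
\norm{f(\pi/\ep)}\leq\exp\Bigl[\frac1\ep\Bigl(\int_{t_j}^\pi\gamma\,dt+2\delta\Bigr)\Bigr]\norm{f(t_j/\ep)},\qquad0\leq j<N.
\end{equation}

\begin{proposition}\label{propperiod}
There is a finite set \(\mathcal K\) of pulses with the following property for small \(\ep\).
If \(E_0\) is continuous and \(\norm{E_0(\tau)}\leq\ep/4\), then there are \(k^0,\dots,k^{N-1}\in\mathcal K\) such that the solution operator \(M\) over \([0,\pi/\ep]\) of
\begin{equation}\label{oneperiod}
\pa_\tau f=\Bigl(L_\ep(\ep\tau)+E_0(\tau)-z\sum_{j<N}B\bigl(V_{k^j}(\tau-t_j/\ep)\bigr)\Bigr)f
\end{equation}
satisfies
\begin{equation}\label{cone}
Mf\in\mathfrak C_{1/2},\qquad\norm{\Pi_*Mf}\geq e^{(\Gamma-2\delta)/\ep}\norm{\Pi_*f}\qquad\text{for all }f\in\mathfrak C_1.
\end{equation}
\end{proposition}

\begin{proof}
Let \(f_*\) be a unit vector spanning \(\Ran\Pi_*\).
Starting from \(f_*\), we apply Lemma \ref{lemgrowth} on the intervals \([t_j,t_{j+1}]\) in turn, with \(\beta=\beta_j\) and \(\beta'=\beta_{j-1}\), where \(\beta_{-1}:=\beta_*\).
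At each step, \(E\) consists of \(E_0\) and of the pulses already chosen, so \(\norm E\leq\ep/4+Cz\leq\ep/2\).
Since \(\beta_*<\beta_{N-1}<\gamma(0)\), we have \(\Pi_\ep^{\beta_{N-1}}(\pi)=\Pi_*\).
Thus
\begin{equation}\label{center}
\norm{Mf_*}\geq e^{(\Gamma-\delta)/\ep},\qquad\norm{(I-\Pi_*)Mf_*}\leq\ep^{3/4}\norm{Mf_*}.
\end{equation}

It remains to pass from \(f_*\) to the whole cone.
Let \(S\) be the solution operator of \eqref{oneperiod} over \([0,t_*/\ep]\), and let \(\mathcal N\) be the kernel of \(\Pi_\ep^{\beta_*}(t_*)S\).
It has codimension at most one.
For \(f'\in\mathcal N\), \eqref{slow3} and \eqref{slow2} give
\[
\norm{Sf'}\leq Ce^{\beta_*t_*/\ep}\norm{f'},\qquad\norm{\Pi_*f'}\leq C\ep\norm{f'}.
\]
In particular \(f_*\notin\mathcal N\).
Every \(f\in\mathfrak C_1\) can therefore be written as \(f=\omega f_*+f'\) with \(\omega\in\C\) and \(f'\in\mathcal N\).
Since \((I-\Pi_*)f'=(I-\Pi_*)f\), we have \(\norm{f'}\leq2\norm{\Pi_*f}\) and \(|\omega|\geq\frac12\norm{\Pi_*f}\).
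By \eqref{upper} with \(t_j=t_*\) and by \eqref{center},
\[
\norm{Mf'}\leq Ce^{(\Gamma-\delta_*+2\delta)/\ep}\norm{f'}\leq Ce^{-\delta/\ep}\norm{\omega Mf_*}.
\]
Hence \eqref{cone} follows from \eqref{center} for small \(\ep\).
\end{proof}

The pulses chosen in one period influence all later periods.
We now make the choice periodic.

\begin{proof}[Proof of Theorem \ref{thmfloquet}]
Item (i) is contained in Proposition \ref{propfrozen}.
For (ii), fix a small \(\ep\).
To a sequence \(\mathbf k_m=(k_m^0,\dots,k_m^{N-1})\in\mathcal K^N\), \(m\in\mathbb Z\), we associate the profile
\begin{equation}\label{profile}
U(t,y)=U_{g_0}(t,y)+z\sum_{m\in\mathbb Z}\sum_{j<N}V_{k_m^j}\Bigl(\frac{t-m\pi-t_j}\ep,y\Bigr).
\end{equation}
By \eqref{tail}, the series converges and \(\norm{U-U_{g_0}}_*\leq Cz\).
Let \(M_m\) be the solution operator of \eqref{linear}, with \(U\) in place of \(U_g\), over \(m\pi\leq t\leq(m+1)\pi\).
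It depends only on the \(\mathbf k_{m'}\) with \(m'\leq m\).
We set \(\mathbf k_m=0\) for \(m<0\) and choose \(\mathbf k_0,\mathbf k_1,\dots\) successively by Proposition \ref{propperiod}, with \(E_0\) given by the earlier pulses.
Then every \(M_m\) with \(m\geq0\) satisfies \eqref{cone}.

Let \(\ell\) be a large integer.
Since \(\mathcal K^N\) is finite, there are \(\ell\leq m_1<m_2\) such that \(\mathbf k_{m_1-i}=\mathbf k_{m_2-i}\) for \(1\leq i\leq\ell\).
Let \(\tilde{\mathbf k}\) be the sequence of period \(m_2-m_1\) which agrees with \(\mathbf k\) for \(m_1\leq m<m_2\).
It then agrees with \(\mathbf k\) for \(m_1-\ell\leq m<m_2\).
By \eqref{tail}, its profile satisfies \(\norm{\tilde U-U}_*\leq C/\ell\) for \(m_1\pi\leq t\leq m_2\pi\).
As \(\ep\) is fixed, \eqref{hardy} and Gronwall's inequality give \(\norm{\tilde M_m-M_m}\leq1\) for \(m_1\leq m<m_2\), provided that \(\ell\) is large enough.
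Since \(\norm f\leq2\norm{\Pi_*f}\) on \(\mathfrak C_1\) and \(\Gamma>4\delta\), it follows from \eqref{cone} that
\[
\tilde M_mf\in\mathfrak C_1,\qquad\norm{\Pi_*\tilde M_mf}\geq e^{(\Gamma-3\delta)/\ep}\norm{\Pi_*f}\qquad(f\in\mathfrak C_1).
\]
By periodicity this holds for every \(m\).

The profile \(\tilde U\) is a bounded periodic solution of the heat equation, and \(g:=\tilde U(\cdot,0)\) is smooth with mean zero.
Thus \(\tilde U=U_g\).
The pulses have disjoint supports, so \(\norm{g-g_0}_{C^K}\leq Cz\ep^{-K}\leq\ep^K\).
Iterating the last display and \eqref{upper}, and using the spectral radius formula, we obtain
\[
\Gamma-3\delta\leq\pi\ep\,\sigma(R,g,\al)\leq\Gamma+2\delta.
\]
Since \(\Gamma=\pi\bar\gamma_\al\) and \(\delta\) is arbitrarily small, this proves (ii).
\end{proof}

\subsection{The nonlinear problem}
The last step is a version of the usual construction of an unstable manifold, applied to wave packets.

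\begin{proof}[Proof of Theorem \ref{thmancient}]
By Theorem \ref{thmfloquet}, for large \(R\) there is a waveform \(g\) of period \(T\) with \(\norm{g-g_0}_{C^K}\leq R^{-K}\) and \(\sigma(R,g,\al)>0\).
From now on \(R\) and \(g\) are fixed, and constants may depend on them.
Let \(\mathbb P\) be the Helmholtz projection onto \(L^2_\sigma(\R^n_+)\), let \(\mathbb A\) be the Stokes operator, and let \(S(t,s)\) be the solution operator of the linear part of \eqref{pert} on \(L^2_\sigma(\R^n_+)\).

{\it\underline{1. The maximal growth rate}.}\quad
The Fourier transform in \(x'\) decomposes \(S(t,s)\) into operators \(S_\xi(t,s)\), \(\xi\in\R^{n-1}\setminus\{0\}\), acting on the fields \(f\in L^2(0,\infty)\) with \(i\xi\cdot(f_1,\dots,f_{n-1})+f_n'=0\) and \(f_n(0)=0\).
The proof of \eqref{hardy} and the energy identity give
\begin{equation}\label{fiber}
\norm{S_\xi(t,s)}\leq e^{(C|\xi|-|\xi|^2)(t-s)}.
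\end{equation}
An orthogonal transformation of the tangential components and the dilation \(y\mapsto|\xi|y\) identify these spaces with a fixed one.
The Stokes operator becomes \(|\xi|^2\) times a fixed self-adjoint operator, and the shear terms become bounded operators which are norm-continuous in \((t,\xi)\).
Hence \(\mathcal M_\xi:=S_\xi(T,0)\) is norm-continuous in \(\xi\neq0\).
The term containing \(\pa_yU_g\) is compact, so by Duhamel's formula \(\mathcal M_\xi\) is a compact perturbation of a contraction.
Its spectrum outside the closed unit disc thus consists of isolated eigenvalues of finite multiplicity.

Let \(e^{\bar\sigma T}\) be the supremum of the spectral radii of the \(\mathcal M_\xi\).
The two-dimensional problem is contained in the fiber \(\xi=\al\mathbf e_1\), so \(\bar\sigma>0\), and \(\bar\sigma<\infty\) by \eqref{fiber}.
Put \(\sigma_0:=\frac34\bar\sigma\) and \(\sigma_1:=\frac54\bar\sigma\).
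We claim that \(\norm{S_\xi(t,s)}\leq Ce^{\sigma_1(t-s)}\), uniformly in \(\xi\).
For small and for large \(|\xi|\) this follows from \eqref{fiber}.
For any other \(\xi\) there is \(j\) with \(\norm{\mathcal M_\xi^j}<e^{\sigma_1jT}\); this inequality persists nearby, and the claim follows by compactness.

Let \(\mathbb X:=D((1+\mathbb A)^{7/8})\).
Since \(n\leq3\), we have \(\mathbb X\subset H^{7/4}\subset H^1\cap L^\infty\).
The claim and parabolic smoothing on unit time intervals \cite[Section 7.1]{Hen} give
\begin{equation}\label{smoothing}
\norm{S(t,s)}_{L^2\to\mathbb X}\leq C\bigl(1+(t-s)^{-7/8}\bigr)e^{\sigma_1(t-s)}.
\end{equation}

{\it\underline{2. Linear ancient solutions}.}\quad
Choose \(\xi_0\neq0\) and an eigenvector \(f_0\) of \(\mathcal M_{\xi_0}\) whose eigenvalue has modulus greater than \(e^{\sigma_0T}\).
For \(\xi\) in a small ball \(\mathcal O\) about \(\xi_0\), with \(\mathcal O\cap(-\mathcal O)=\emptyset\), let \(Q_\xi\) be the Riesz projection of \(\mathcal M_\xi\) along a small circle around this eigenvalue.
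Then \(\norm{Q_\xi f_0}\geq\frac12\norm{f_0}\) and \(\norm{\mathcal M_\xi^{-j}Q_\xi}\leq Ce^{-\sigma_0jT}\) for \(j\geq0\), the inverse being taken on \(\Ran Q_\xi\).
For \(\chi\in L^2(\mathcal O)\) we set
\[
v^\chi(x,t):=\Re\int_{\mathcal O}e^{i\xi\cdot x'}\chi(\xi)\,\bigl(S_\xi(t,-jT)\mathcal M_\xi^{-j}Q_\xi f_0\bigr)(y)\,d\xi,\qquad t\geq-jT.
\]
This does not depend on \(j\), and it solves the linear problem for all times.
By Plancherel's theorem and \eqref{smoothing}, \(\norm{v^\chi(0)}_{L^2}\geq C^{-1}\norm\chi_{L^2}\) and
\[
\norm{v^\chi}_{\mathbb Y}:=\sup_{t\leq0}e^{-\sigma_0t}\norm{v^\chi(t)}_{\mathbb X}\leq C\norm\chi_{L^2}.
\]

{\it\underline{3. The fixed point}.}\quad
Let \(\mathbb Y\) be the space of real \(v\in C((-\infty,0];\mathbb X)\) for which this norm is finite, and put
\[
\mathcal B(v,\tilde v)(t):=\int_{-\infty}^tS(t,s)\,\mathbb P(v\cdot\nabla\tilde v)(s)\,ds.
\]
We have \(\norm{v\cdot\nabla\tilde v}_{L^2}\leq C\norm v_{\mathbb X}\norm{\tilde v}_{\mathbb X}\) and \(2\sigma_0>\sigma_1\).
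Hence \eqref{smoothing} gives \(\norm{\mathcal B(v,\tilde v)}_{\mathbb Y}\leq C\norm v_{\mathbb Y}\norm{\tilde v}_{\mathbb Y}\).
For \(\chi\) in a small ball of \(L^2(\mathcal O)\), the contraction principle yields \(v\in\mathbb Y\) with
\[
v=v^\chi-\mathcal B(v,v),\qquad\norm{v-v^\chi}_{\mathbb Y}\leq C\norm\chi_{L^2}^2.
\]
The equation shows that \(v\) determines \(\chi\).
After shrinking the ball, the estimate shows that \(v(0)\neq0\) for \(\chi\neq0\), and that \(\norm{v(t)}_{L^2}+\norm{v(t)}_{L^\infty}\leq e^{\sigma_0t}\).

On every finite interval, \(v\) satisfies the Duhamel formula for \eqref{pert}, a semilinear parabolic equation whose lower-order terms are smooth in \((t,v)\in\R\times\mathbb X\) with values in \(L^2_\sigma\).
By the regularity theory for such equations \cite[Sections 3.3 and 3.5]{Hen}, \(v\) is a strong solution in \(C((-\infty,0];D(\mathbb A))\cap C^1((-\infty,0];L^2)\).
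Undoing the translation in \(x_1\) preserves this class and all the norms, and \(u=u^g+v\) is a bounded ancient solution of \eqref{NS}.
Finally, \(v(t)\) is nonzero and square integrable for \(t\) near zero, so it depends on \(x'\).
Hence \(u\) is not a shear flow.
\end{proof}

\appendix
\section{Proofs of auxiliary lemmas}

\subsection{Proof of Lemma \ref{lemspec}}\label{appspec}
Let \(U=U_{g_0}(t,\cdot)\), \(G_\ep:=(\la+\ep A+i\al PU)^{-1}\) and \(\mathcal Tf:=P(U'f_2\mathbf e_1)\).
The operator \(i\al PU\) is bounded and skew-adjoint on \(H\), so \(\norm{G_\ep}\leq1/\Re\la\).
For \(f\in D(A)\),
\[
G_\ep(\la+i\al PU)f-f=-\ep G_\ep Af\to0.
\]
By density, \(G_\ep\to G_0\) strongly, and in the same way \(G_\ep^*\to G_0^*\).
Since \(\mathcal T\) is compact, \(G_\ep\mathcal T\) and \(G_\ep\mathcal TG_\ep\) converge in norm.
These operators are equicontinuous in \((\la,t)\), so the convergence is locally uniform.
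Now (i) follows from
\[
\cR_\ep=(I+G_\ep\mathcal T)^{-1}G_\ep=G_\ep-(I+G_\ep\mathcal T)^{-1}G_\ep\mathcal TG_\ep.
\]
The last term converges in norm, and \(G_\ep\) is holomorphic in \(\{\Re\la>0\}\).
Hence the integrals of \(\cR_\ep\) over closed contours in this half-plane converge in norm.

For \(|\arg\la|\leq\frac{3\pi}4\) we have \(\norm{(\la+\ep A)^{-1}}\leq\sqrt2/|\la|\).
By \eqref{hardy} and a Neumann series, there is \(\la_0\), independent of \(\ep\) and \(t\), such that \(\norm{\cR_\ep}\leq3/|\la|\) in this sector for \(|\la|\geq\la_0\).
Choose \(\kappa\in(0,\beta/2)\) such that no \(L_0(t)\), \(t\in J\), has spectrum in \(|\Re\la-\beta|\leq2\kappa\).
By (i), the same holds for \(L_\ep(t)\) when \(\ep\) is small.
So \(\Pi\) and \(e^{-sL_\ep}\Pi\) are integrals over a fixed closed contour in \(\{\Re\la\geq\beta+2\kappa\}\).
This gives the convergence of \(\Pi\) and the second bound in \eqref{dichotomy}.

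The operator \(e^{sL_\ep}(I-\Pi)\) is the integral of \((2\pi i)^{-1}e^{\la s}\cR_\ep\) over the segment \(\Re\la=\beta-2\kappa\), \(|\Im\la|\leq\la_0\), continued by rays in the directions \(e^{\pm3\pi i/4}\).
This gives the first bound for \(s\geq1\).
For \(s\leq1\) it follows from \(\norm{e^{sL_\ep}}\leq e^{s\norm{B(U)}}\).\qed

\subsection{Proof of Lemma \ref{lemslow}}
Fix \(\tau\), and write \(L=L_\ep(t_0+\ep\tau)\) and \(\Pi=\Pi(\tau)\).
Then \(\pa_sf=Lf+\tilde h\) on \([0,\tau_1]\), where
\[
e^{-bs}\norm{\tilde h(s)}\leq C\ep(1+|s-\tau|)N_b(f)+N_b(h).
\]
Duhamel's formula, forward from \(0\) and backward from \(\tau_1\), gives
\begin{align*}
(I-\Pi)f(\tau)&=e^{\tau L}(I-\Pi)f(0)+\int_0^\tau e^{(\tau-s)L}(I-\Pi)\tilde h(s)\,ds,\\
\Pi f(\tau)&=e^{-(\tau_1-\tau)L}\Pi f(\tau_1)-\int_\tau^{\tau_1}e^{-(s-\tau)L}\Pi\tilde h(s)\,ds.
\end{align*}
By \eqref{dichotomy}, both kernels are bounded by \(Ce^{b(\tau-s)-\kappa|\tau-s|}\).
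This proves \eqref{slow1} and \eqref{slow2}.
We add these two inequalities, estimate \((I-\Pi(\tau_1))f(\tau_1)\) by \eqref{slow1}, and absorb \(C\ep N_b(f)\) into the left-hand side.
This yields \eqref{slow3}.\qed

\subsection{Proof of Lemma \ref{lemlayer}}\label{applayer}
The field \(f=f^\ep\), \(\ep\geq0\), satisfies
\[
(i\al q,q')=\Phi+\ep f'',\qquad\Phi:=\varphi-(\la+i\al U+\ep\al^2)f-U'f_2\mathbf e_1,
\]
for some \(q\in H^1\), and \(\Phi\) is bounded in \(L^2\) by Lemma \ref{lemspec}(i).
Taking the divergence gives \(q''-\al^2q=i\al\Phi_1+\Phi_2'\).
Hence \(q=\tilde q+q_0e^{-\al y}\) with \(\tilde q\) bounded in \(H^1_0\).
Choose \(\vartheta\in C_c^\infty(0,\infty)\) with \(\int\vartheta e^{-\al y}dy=1\).
The identity \(i\al\int q\vartheta=\int\Phi_1\vartheta+\ep\int f_1\vartheta''\) shows that \(q_0\) is bounded.
Therefore the right-hand side of
\begin{equation}\label{scalar}
(\la+i\al U+\ep\al^2)f_1-\ep f_1''=\Psi^\ep:=\varphi_1-U'f_2-i\al q
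\end{equation}
is bounded in \(H^1\).
For \(\ep=0\) this bounds \(f_1^0\) in \(H^1\).

For \(\ep>0\), \(f_1\) vanishes at \(0\) and at infinity, and \(\Re(f_1''\bar f_1)\leq0\) at a maximum of \(|f_1|\).
Hence \(\norm{f_1}_{L^\infty}\leq\norm{\Psi^\ep}_{L^\infty}/\Re\la\leq C\).
By Lemma \ref{lemspec}(i) and \eqref{scalar}, \(\Psi^\ep\to(\la+i\al U)f_1^0\) in distributions, and thus locally uniformly on \([0,\infty)\).
The functions \(Z\mapsto f_1^\ep(\sqrt\ep Z)\) are bounded in \(C^2\) by \eqref{scalar}.
Each of their limit points is a bounded solution of
\[
l^2X-X''=l^2f_1^0(0),\qquad X(0)=0.
\]
The only such solution is \(f_1^0(0)(1-e^{-lZ})\).

The field \(w=w^\ep\) satisfies the same system with \(\Phi=\varphi^*-(\bar\mu-i\al U+\ep\al^2)w-U'w_1\mathbf e_2\).
So its pressure is bounded in \(H^1\), and \(\overline{w_1}\) solves \eqref{scalar} with \(\mu\) in place of \(\la\) and with right-hand side \(\overline{\varphi_1^*-i\al q}\).
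The preceding argument applies without change.\qed

\end{document}
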